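\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The multitype contact process with unequal death rates:\\
a counterexample to Neuhauser's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
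\maketitle

\begin{abstract}
\noindent We study the two-type contact process of Neuhauser (1992), in which
type $i$ gives birth onto vacant neighbors at rate $\lambda_i$ and dies at rate
$\delta_i$. Neuhauser conjectured that the type with the larger ratio
$\lambda_i/\delta_i$ excludes the other, and proved this for equal death rates.
We show that on $\Z$ the conjecture fails for every pair of unequal death rates.
When $\lambda_1/\delta_1=\lambda$ is large, the outcome of the competition
switches at
$\lambda_2/\delta_2=\lambda-(\Phi(\delta_2/\delta_1)+o(1))\lambda^{-3}$, where
$\Phi$ is an explicit rational function, positive on $(1,\infty)$. Thus the type
with the shorter lifetime can win with the smaller ratio. The proof rests on the
sign of an edge speed, as in Leproult and Vares (2026). We express the speed of the
interface through the gain produced by one additional site at each edge, and we
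compute its first nonzero term.

\medskip
\noindent\textbf{MSC2020 subject classifications:} 60K35; 82C22; 92D25.
\end{abstract}

\section{Introduction}

The multitype contact process, introduced by Neuhauser~\cite{Neuhauser1992}, is
the following Markov process $(\xi_t)_{t\ge0}$ on $\{0,1,2\}^{\Z^d}$. A site in
state $0$ is \emph{vacant}, and the states $1$ and $2$ are two competing
\emph{types}. For $i=1,2$, a site of type $i$ becomes vacant at rate
$\delta_i>0$, and a vacant site takes type $i$ at rate $\lambda_i$ times the
number of its nearest neighbors of type $i$.

When type $i$ is alone, the process is an ordinary contact process with
parameter $\lambda_i/\delta_i$, run at speed $\delta_i$. Its probability of
survival and its upper invariant measure $\bar\nu_i$ depend only on this ratio.
They are nontrivial when the ratio exceeds a critical value $\lambda_c$, which
is at most $2$ in dimension one~\cite[Ch.~VI]{Liggett1985}.

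We say that \emph{type $2$ excludes type $1$} if, for every initial
configuration with infinitely many sites of type $2$,
\begin{enumerate}
\item[(i)] almost surely, each site is of type $1$ during a bounded set of times
only;
\item[(ii)] $\xi_t$ converges in law to $\bar\nu_2$.
\end{enumerate}
Exclusion of type $2$ by type $1$ is defined symmetrically.

For $\delta_1=\delta_2$ and translation invariant initial laws,
Neuhauser~\cite{Neuhauser1992} proved that a supercritical type with the larger
birth rate drives the density of the other type to zero. She conjectured that,
for general death rates, this is true of the type with the larger ratio
$\lambda_i/\delta_i$. This is the prediction of the mean-field equations, and it
is listed as an open problem in Durrett's survey~\cite{Durrett2009}. Equal death
rates are now well understood: see Mountford, Barrios Pantoja and
Valesin~\cite{MPV2019} for distinct birth rates, and Andjel, Miller and
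Pardoux~\cite{AMP2010} and Valesin~\cite{Valesin2010} for the symmetric process
on $\Z$. Recent results on the one-dimensional interface are due to Alvarenga
and Valesin~\cite{AV2026}. For unequal death rates, Stover~\cite{Stover2020}
obtained by stochastic comparison a sufficient condition for the type with the
larger ratio to survive. De Oliveira and Dickman~\cite{OD2017} studied equal
ratios numerically, and reported an advantage for the slower type in small
systems. To our knowledge, the conjecture has so far been neither proved nor
disproved for any pair of unequal death rates.

\subsection{Main result}

From now on $d=1$. For $\rho>0$, set
\begin{equation}\label{eq:Phi}
  \Phi(\rho):=\frac{3\,(\rho^2-1)(5\rho^2+38\rho+5)}{64\,(\rho+3)^2(3\rho+1)^2}.
\end{equation}
We prove the following.

\begin{theorem}\label{thm:main}
Let $\delta_1,\delta_2>0$, let $\rho=\delta_2/\delta_1$, and let
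$\sigma\ne\Phi(\rho)$ be a real number. There is $\lambda_0$ such that, if
$\lambda\ge\lambda_0$ and
\[
  \frac{\lambda_1}{\delta_1}=\lambda,
  \qquad
  \frac{\lambda_2}{\delta_2}=\lambda-\frac{\sigma}{\lambda^3},
\]
then type $2$ excludes type $1$ when $\sigma<\Phi(\rho)$, and type $1$ excludes
type $2$ when $\sigma>\Phi(\rho)$.
\end{theorem}

Since $\Phi(\rho)>0$ for $\rho>1$, the choices $\sigma=\Phi(\rho)/2$ and
$\sigma=0$ give the two assertions below.

\begin{corollary}\label{cor:main}
Let $\delta_2>\delta_1$. There are birth rates with
$\lambda_1/\delta_1>\lambda_2/\delta_2>\lambda_c$ for which type $2$ excludes
type $1$. Moreover, type $2$ excludes type $1$ whenever the two ratios are equal
and large enough.
\end{corollary}

Neuhauser's conjecture is therefore false on $\Z$, however close the two death
rates are. The process is monotone in $\lambda_2$, so Theorem~\ref{thm:main}
also locates the true threshold, which differs from the conjectured one by a
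term of order $\lambda^{-3}$.

\begin{remark}
The theorem concerns dimension one and large ratios. It does not identify the
winner for ratios close to $\lambda_c$, and it leaves the conjecture open for
$d\ge2$.
\end{remark}

We fix $\rho$ and $\sigma$, write $\ep:=1/\lambda$, and divide all rates by
$\lambda_1$. The birth rates become $1$ and $r$, and the death rates $\ep_1$ and
$r\ep_2$, where
\begin{equation}\label{eq:param}
  r=\rho\,(1-\sigma\ep^4),
  \qquad \ep_1=\ep,
  \qquad \ep_2=\frac{\ep}{1-\sigma\ep^4}=\ep+\sigma\ep^5+O(\ep^9).
\end{equation}
We always assume that $\ep$ is small. Constants, including those in $O(\cdot)$,
may depend on $\rho$, on $\sigma$ and on the fixed integers and finite sets
appearing in a formula, but never on $\ep$.

All initial configurations are realized on one graphical construction, made of
independent Poisson processes indexed by all real times. Let
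$\beta:=\frac12\min\{1,\rho\}$. Each ordered pair of neighbors carries
\emph{neutral arrows} at rate $\beta$, \emph{$1$-arrows} at rate $1-\beta$ and
\emph{$2$-arrows} at rate $r-\beta$. Each site carries \emph{$1$-marks} at rate
$\ep_1$, \emph{$2$-marks} at rate $r\ep_2$ and \emph{idle marks} at rate
$\beta/3-\ep_1-r\ep_2$. A site of type $i$ passes its type to a vacant neighbor
along neutral arrows and $i$-arrows, and becomes vacant at $i$-marks. Idle marks
have no effect on $\xi$.

Each arrow and each mark preserves the sitewise order induced by $1<0<2$, so the
process is monotone in its initial configuration for this order. In addition,
let $\Xi^*$ be the contact process which starts from $\Z$, uses only the neutral
arrows, and is killed by the marks of all three kinds. Its rates $\beta$ and
$\beta/3$ are supercritical and do not depend on $\ep$. If $\xi_0$ has no vacant
site, then
\begin{equation}\label{eq:dom}
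  \Xi^*_t\subseteq\{x:\xi_t(x)\ne0\}\qquad\text{for all }t\ge0 .
\end{equation}

\subsection{Sketch of the proof}

Edge speeds also appear in the work of Leproult and Vares~\cite{LV2026} on oriented
percolation with randomly enhanced lines. They reduce survival to the sign of an
edge speed which vanishes in a reference model, and they find this sign through
Russo's formula. The change of speed is a sum of gains, each produced by one
additional site at the edge, and an argument going back to
Durrett~\cite{Durrett1980} shows that each gain is at least one lattice spacing.

Here the relevant speed is that of the interface between the two types. Each type affects
the other only by blocking births at its edge. In the reference model the
blocking is independent of the configuration, so that each type is a boundary
modified contact process in the sense of Durrett and Schinazi~\cite{DS2000}, and
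equal ratios give speed zero. The true blocking is a centered perturbation of
this model. The analogue of Russo's formula is then a covariance between the
blocking and the gain. The constant part of the gain cancels, and the sign is
decided by the excess, which has to be computed.

In Section~\ref{sec:speeds}, we express the limit points of the interface speed
through stationary laws of the process seen from the interface. In
Section~\ref{sec:vacancies}, we find the leading order of the probability of
each pattern of vacancies under these laws. Section~\ref{sec:blocking} carries
the expansion far enough to detect a correlation with the blocking. Such
expansions in the death rate are classical in physics, see~\cite{JD1993}; here
all remainders are controlled. In Section~\ref{sec:strict}, we prove the
covariance formula and obtain the sign of the speed. Theorem~\ref{thm:main} is
deduced in Section~\ref{sec:exclusion}.

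\section{Edge speeds}\label{sec:speeds}

In this section, $\xi_0$ equals $1$ on $(-\infty,0]$ and $2$ on $[1,\infty)$.
Let $R_t$ be the rightmost site of type $1$ and $L_t$ the leftmost site of
type $2$. The types cannot cross, so $R_t<L_t$. With $\N=\{1,2,\dots\}$, define
\[
  m_t:=L_t-R_t-1,\quad
  V^1_t:=\{k\in\N:\xi_t(R_t-k)=0\},\quad
  V^2_t:=\{k\in\N:\xi_t(L_t+k)=0\}.
\]
Omitting the time index, we also set
\[
  G_i:=\min(\N\setminus V^i)-1,\qquad
  W:=m+G_1+G_2,\qquad
  \chi:=\ind\{m\ge1\}.
\]
Thus $G_i$ is the length of the gap just behind the edge of type $i$, and births
at the two edges are blocked when $\chi=0$. Infinitely many sites on each side
carry no mark during $[0,t]$, so $R$, $L$ and $W$ are almost surely bounded on
bounded time intervals.

The process $X_t:=(m_t,V^1_t,V^2_t)$ is Markov, with generator
$\cL=\cL_1+r\cL_2$, where $\cL_i$ describes the following transitions.
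\begin{itemize}
\item Each $k\in\N\setminus V^i$ joins $V^i$ at rate $\ep_i$.
\item Each $k\in V^i$ leaves $V^i$ at a rate equal to the number of its
neighbors $k\pm1$ outside $V^i$. The point $0$ is always outside $V^i$.
\item At rate $\chi$, the edge \emph{advances}: $(m,V^i)$ becomes
$(m-1,V^i+1)$.
\item At rate $\ep_i$, the edge \emph{retreats}: $(m,V^i)$ becomes
$(m+G_i+1,\theta V^i)$, where $\theta V^i:=(V^i-G_i-1)\cap\N$.
\end{itemize}
The drifts of $R$ and $L$ are therefore, respectively,
\begin{equation}\label{eq:drifts}
  \chi-\ep_1(1+G_1)
  \qquad\text{and}\qquad
  -r\bigl(\chi-\ep_2(1+G_2)\bigr).
\end{equation}

\begin{definition}\label{def:adm}
Let $C_0$ be the constant of Lemma~\ref{lem:tail} below. A probability measure
$\mu$ on $\Z_+\times2^{\N}\times2^{\N}$ is \emph{admissible} if
$\mu(W^2)\le C_0$ and $\mu(\cL\phi)=0$ for every function
\[
  \phi=f(m)\,\ind\{S\subseteq V^1,\ T\subseteq V^2\},
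\]
with $f$ bounded and $S,T\subset\N$ finite. Its \emph{speed} $v(\mu)$ is defined
by
\begin{equation}\label{eq:v}
  \Bigl(1+\frac1r\Bigr)v(\mu)
  =\ep_2\bigl(1+\mu(G_2)\bigr)-\ep_1\bigl(1+\mu(G_1)\bigr).
\end{equation}
\end{definition}

By truncation and dominated convergence, an admissible measure also satisfies
$\mu(\cL f(m))=0$ for every Lipschitz function $f$.

\begin{proposition}[Limit points of the edge speeds]\label{prop:speeds}
Almost surely, every sequence of times tending to infinity has a subsequence
along which $R_t/t$ and $L_t/t$ both converge to $v(\mu)$, for some admissible
measure $\mu$.
\end{proposition}

The proof needs a lemma, which says that the interface does not spend much time
next to large gaps.

\begin{lemma}\label{lem:tail}
There is a constant $C_0$ such that, for all small $\ep$, almost surely
\[
  \limsup_{t\to\infty}\frac1t\int_0^tW_s^2\,ds\le C_0 .
\]
\end{lemma}

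\begin{proof}
For a finite interval $I$, let $\tau(I,s)$ be the extinction time of the dual of
$\Xi^*$, run backwards from $I\times\{s\}$. This dual is a supercritical contact
process. Hence, by~\cite{DG1983}, see also~\cite[Theorem~I.2.30]{Liggett1999},
there are $C,\alpha>0$ such that, for all $I$ and $t$,
\[
  \PP(\tau(I,s)<\infty)\le Ce^{-\alpha|I|},
  \qquad
  \PP(t<\tau(I,s)<\infty)\le Ce^{-\alpha t}.
\]
For $\ell\ge1$, let $Y_\ell(x,s)$ be the indicator that
$\max\{g,\lceil\tau([x,x+g),s)\rceil\}=\ell$ for some $g\ge1$. It depends only
on the arrows and marks in the time interval $[s-\ell,s]$, and
$\EE[Y_\ell(x,s)]\le C\ell e^{-\alpha\ell}$. Put $R_s:=0$ for $s<0$, and
\[
  Z_{\ell,s}:=\sum_{x:\,|x-R_{s-\ell}|\le6\ell^5}Y_\ell(x,s).
\]

Suppose that $W_s\ge1$. The longest of the three vacant intervals counted in
$W_s$ is of the form $[x,x+g)$, with $W_s\le3g$ and $|x-R_s|\le5g$.
By~\eqref{eq:dom}, its dual dies out. So $Y_\ell(x,s)=1$ for some $\ell\ge g$.
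For this $\ell$, either $|R_s-R_{s-\ell}|>\ell^5$ or $Z_{\ell,s}\ge1$. In all
cases,
\[
  W_s^2\le9\sum_{\ell\ge1}\ell^2
  \bigl(\ell^{-5}|R_s-R_{s-\ell}|+Z_{\ell,s}\bigr).
\]
Let $U_t$ be the total variation of $R$ on $[0,t]$. Since
$\int_0^t|R_s-R_{s-\ell}|\,ds\le\ell U_t$, we get
\begin{equation}\label{eq:WU}
  \int_0^tW_s^2\,ds\le CU_t+J_t,
  \qquad
  J_t:=9\sum_{\ell\ge1}\ell^2\int_0^tZ_{\ell,s}\,ds .
\end{equation}

By translation invariance, $Z_{\ell,s}$ is independent of the graphical
construction before time $s-\ell$, and
$\EE[Z_{\ell,s}^2]\le C\ell^{11}e^{-\alpha\ell}$. In particular $Z_{\ell,s}$ and
$Z_{\ell,s'}$ are independent when $|s-s'|\ge\ell$, so that
\[
  \Var\Bigl(\int_0^tZ_{\ell,s}\,ds\Bigr)\le Ct\,\ell^{12}e^{-\alpha\ell}.
\]
Summing over $\ell$, with Minkowski's inequality for the variance, gives
$\EE[J_t]\le Ct$ and $\Var(J_t)\le Ct$. By Chebyshev's inequality and the
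Borel--Cantelli lemma along the times $2^k$, and since $J$ is nondecreasing,
$\limsup J_t/t\le C$ almost surely.

Now let $I_t:=\int_0^t(1+W_s^2)\,ds$, which is finite. The compensator of $U$ is
$\int_0^t(\chi+\ep(1+G_1))\,ds\le t+\ep I_t$. The compensated process is a
locally square integrable martingale with bracket at most $3I_t$, so it is
$o(I_t)$ by the strong law for martingales. Inserting this in~\eqref{eq:WU}
gives, almost surely as $t\to\infty$,
\[
  I_t\le Ct+C\ep I_t+o(I_t).
\]
The lemma follows as soon as $C\ep\le1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:speeds}]
Let $\mu_t$ be the empirical measure of $(X_s)_{0\le s\le t}$. For
$\phi=\ind\{m=j,\,S\subseteq V^1,\,T\subseteq V^2\}$, the function $\cL\phi$ is
bounded and continuous for the product topology. The martingale
$\phi(X_t)-\int_0^t\cL\phi(X_s)\,ds$ has bracket $O(t)$, so
$\mu_t(\cL\phi)\to0$. This holds almost surely for all such $\phi$ at once.
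Likewise, by Lemma~\ref{lem:tail}, $R_t$ and $L_t$ differ from the integrals of
their drifts by $o(t)$.

By the same lemma, any sequence of times tending to infinity has a subsequence
along which $\mu_t$ converges weakly to a measure $\mu$ with $\mu(W^2)\le C_0$,
and $W$ is uniformly integrable along it. We have $\mu(\cL\phi)=0$ for the
functions above. Summing over $j$ shows that $\mu$ is admissible. Along the
subsequence, $R_t/t$ and $L_t/t$ converge to the $\mu$-averages of the two
drifts in~\eqref{eq:drifts}. These averages are equal, because their difference
is $\mu(\cL m)=0$. Eliminating $\mu(\chi)$ between them gives~\eqref{eq:v}.
\end{proof}

\section{Vacancies near the interface}\label{sec:vacancies}

In Sections~\ref{sec:vacancies} to~\ref{sec:strict}, $\mu$ is an admissible
measure, and all estimates are uniform in $\mu$. For $j\ge0$ and finite sets
$S,T\subset\N$, we call $(j,S,T)$ a \emph{pattern} of \emph{size} $j+|S|+|T|$,
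and write
\[
  p_j(S,T):=\mu(m=j,\ S\subseteq V^1,\ T\subseteq V^2),
  \qquad
  x^i_S:=\mu(S\subseteq V^i).
\]
By convention, every quantity indexed by a set containing $0$ vanishes. Let
$\partial S$ be the set of pairs $(k,k')$ with $k\in S$,
$k'\in\Z_+\setminus S$ and $|k-k'|=1$. Its cardinality is twice the number of
maximal intervals of $S$.

Admissibility gives two families of equations. First, with $x=x^i$ and $V=V^i$,
\begin{multline}\label{eq:one}
  \ep_i\sum_{k\in S}(x_{S\setminus k}-x_S)
  -\sum_{(k,k')\in\partial S}(x_S-x_{S\cup k'})\\
  +\mu\bigl(\chi\,(\ind\{S-1\subseteq V\}-\ind\{S\subseteq V\})\bigr)
  +\ep_i\bigl(\mu(S\subseteq\theta V)-x_S\bigr)=0 .
\end{multline}
Second, for every pattern,
\begin{equation}\label{eq:two}
  Q_1+rQ_2=0 .
\end{equation}
Here, with $S^g:=[1,g]\cup(S+g+1)$,
\begin{align*}
  Q_1:={}&\ep_1\sum_{k\in S}\bigl(p_j(S\setminus k,T)-p_j(S,T)\bigr)
   -\sum_{(k,k')\in\partial S}\bigl(p_j(S,T)-p_j(S\cup k',T)\bigr)\\
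  &+p_{j+1}(S-1,T)-\bigl(\ind\{j\ge1\}+\ep_1\bigr)\,p_j(S,T)\\
  &+\ep_1\sum_{g=0}^{j-1}
   \bigl(p_{j-g-1}(S^g,T)-p_{j-g-1}(S^g\cup\{g+1\},T)\bigr),
\end{align*}
and $Q_2$ is obtained by exchanging the two sides. The first line accounts for
deaths and births behind the edge. The second contains the inflow by an advance
and the outflow by an advance or a retreat. The third is the inflow by a retreat
across a gap of length $g$.

Define $u_0=\pi_0=1$ and, for $n\ge1$,
\begin{equation}\label{eq:upi}
  2u_n=\sum_{g=0}^{n-1}u_gu_{n-1-g},
  \qquad
  \pi_n=\sum_{g=0}^{n-1}u_g\pi_{n-1-g}.
\end{equation}
Thus $(u_1,u_2,u_3)=(\frac12,\frac12,\frac58)$ and
$(\pi_1,\pi_2,\pi_3)=(1,\frac32,\frac52)$. Let $u(S)$ be the product of
$u_{|I|}$ over the maximal intervals $I$ of $S$.

\begin{proposition}[Independence at leading order]\label{prop:leading}
For every pattern $(j,S,T)$ of size $n$,
\[
  p_j(S,T)=\pi_j\,u(S)\,u(T)\,\ep^n+O(\ep^{n+1}).
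\]
\end{proposition}

We begin with upper bounds of the right order.

\begin{lemma}\label{lem:apriori}
For every pattern $(j,S,T)$ of size $n$,
\[
  \mu(m\ge j,\ S\subseteq V^1,\ T\subseteq V^2)=O(\ep^n).
\]
Moreover, $\mu(G_i\ind\{G_i\ge n\})=O(\ep^n)$ for every $n\ge1$ and $i=1,2$.
\end{lemma}

\begin{proof}
\emph{One side.} Let $|S|=n\ge1$, and let $S'$ be obtained from $S$ by moving
its smallest point $k$ to $k-1$. In the second sum of~\eqref{eq:one} we keep
only the pair $(k,k-1)$, and use $x_{S\cup\{k-1\}}\le x_{S'}$. In the last term
we distinguish the cases $G_i=g<n$ and $G_i\ge n$. Discarding the other
nonpositive terms, we find
\[
  x_S\le x_{S'}+x_{S-1}+\ep_i\sum_{k\in S}x_{S\setminus k}
  +\ep_i\Bigl(\sum_{g=0}^{n-1}x_{S+g+1}+x_{[1,n]}\Bigr).
\]
Let $M_n:=\sup_{|S|=n}4^{-\Sigma S}x_S\le1$, where $\Sigma S$ is the sum of the
elements of $S$. Then
\[
  M_n\le\tfrac12M_n+n\ep_iM_{n-1}+\ep_i(n4^{n^2}+1)M_n .
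\]
Hence $M_n\le4n\ep_iM_{n-1}$ when $\ep$ is small in terms of $n$, and
$x^i_S=O(\ep^{|S|})$ for every $S$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Gtail}
  \mu\bigl((G_i+1)\ind\{G_i\ge2k\}\bigr)=O(\ep^k).
\end{equation}
Together with $\mu(G_i\ge n)=x^i_{[1,n]}=O(\ep^n)$, this proves the second
assertion.

\emph{The central gap.} Applying $\mu(\cL f)=0$ to $f=(m-n)^+$ and
using~\eqref{eq:Gtail}, we obtain, for every $k\ge1$,
\begin{align*}
  \mu(m>n)
  &\le C\ep\sum_{i=1,2}\mu\bigl((G_i+1)\ind\{m+G_i\ge n\}\bigr)\\
  &\le Ck\ep\,\mu(m>n-2k)+O(\ep^k).
\end{align*}
Iterating $k$ times gives
\begin{equation}\label{eq:mtail}
  \mu(m>2k^2)=O(\ep^k).
\end{equation}

\emph{General patterns.} We show by induction on $k$ that $p_j(S,T)=O(\ep^k)$
for all patterns of size at least $k$. The case $k=0$ is trivial. Let $k\ge1$.
By the two preceding steps, the bound holds for patterns of size larger than
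$2k^2+2k$. For a pattern of size $n\ge1$, the coefficient of $p_j(S,T)$
in~\eqref{eq:two} is at most $-\min\{1,r\}$. The positive terms are finitely
many. They involve patterns of size $n+1$ with bounded coefficients, and
patterns of size $n-1$ with coefficients $O(\ep)$. A downward induction on $n$,
from $2k^2+2k$ to $k$, therefore proves the bound. Summing over the values of
$m$ and using~\eqref{eq:mtail} gives the first assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:leading}]
We use induction on $n$. The case $n=0$ follows from $\mu(m\ge1)=O(\ep)$. For
$n\ge1$, Lemma~\ref{lem:apriori} and the induction hypothesis give
\begin{multline*}
  Q_1=-\bigl(|\partial S|+\ind\{j\ge1\}\bigr)p_j(S,T)\\
  +\ep^nu(T)\Bigl(\pi_j\sum_{k\in S}u(S\setminus k)
  +u(S)\sum_{g=0}^{j-1}u_g\pi_{j-g-1}\Bigr)+O(\ep^{n+1}).
\end{multline*}
By~\eqref{eq:upi}, the first sum equals $|\partial S|u(S)$ and the second equals
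$\ind\{j\ge1\}\pi_j$. Thus
\[
  Q_1=-\bigl(|\partial S|+\ind\{j\ge1\}\bigr)
  \bigl(p_j(S,T)-\pi_ju(S)u(T)\ep^n\bigr)+O(\ep^{n+1}).
\]
The same holds for $Q_2$ with $\partial T$ in place of $\partial S$,
and~\eqref{eq:two} concludes the proof.
\end{proof}

\section{Blocking and gaps}\label{sec:blocking}

Let $c^i_S:=\Cov_\mu(\chi,\ind\{S\subseteq V^i\})$. This section finds the first
order at which these covariances do not vanish.

\begin{proposition}[Correlation with the blocking]\label{prop:cov}
For every finite $S\subset\N$ and $i=1,2$, we have $c^i_S=O(\ep^4)$, and
$c^i_S=O(\ep^5)$ if $|S|\ge3$. Moreover, with $\kappa:=\frac{3}{16(3+r)}$,
\[
  c^1_{\{1\}}=-\frac{2(1+r)}{3+r}\,\kappa\,\ep^4+O(\ep^5),
  \qquad
  c^1_{\{1,2\}}=\kappa\,\ep^4+O(\ep^5).
\]
The same formulas hold for $c^2$, with $r$ replaced by $1/r$, also in $\kappa$.
\end{proposition}

Write $A_{S|T}$, $B_{S|T}$, $D_{S|T}$ and $F_{S|T}$ for
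$\ep^{-j}p_j(S,T)/\mu(m=0)$ with $j=0,1,2,3$ respectively. We omit $T$ when it
is empty, and write sets as lists, so that $A_{12|1}$ refers to $S=\{1,2\}$ and
$T=\{1\}$. The leading term of each of these quantities is given by
Proposition~\ref{prop:leading}.

\begin{lemma}\label{lem:expansion}
Up to errors $O(\ep^3)$,
\[
  A_1=B_1=\tfrac12\ep-\tfrac14\ep^2,\qquad
  A_k=B_k=\tfrac12\ep+\tfrac14\ep^2\quad(k\ge2),\qquad
  D_1-D_\emptyset A_1=-\kappa\ep^2 .
\]
Up to errors $O(\ep^4)$,
\[
  B_\emptyset=1,\qquad
  B_1-A_1=\frac{1-r}{3+r}\,\kappa\,\ep^3,\qquad
  B_{12}-A_{12}=\kappa\ep^3 .
\]
\end{lemma}

\begin{proof}
We only use that $\ep_i=\ep(1+O(\ep^4))$. The argument therefore applies to both
sides, with $1/r$ in place of $r$ for the second one.

Equation~\eqref{eq:two} for the empty pattern gives $B_\emptyset=1+O(\ep^4)$.
For $H\in\{A,B,D\}$, put
\[
  \cB H_S:=\ep\sum_{k\in S}(H_{S\setminus k}-H_S)
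  -\sum_{(k,k')\in\partial S}(H_S-H_{S\cup k'}).
\]
The cases that we need are the following, where $H_{0,1}=0$:
\begin{align*}
  \cB H_k&=\ep(H_\emptyset-H_k)-2H_k+H_{k-1,k}+H_{k,k+1},\\
  \cB H_{12}&=\ep(H_1+H_2-2H_{12})-2H_{12}+H_{123},\\
  \cB H_{13}&=\ep(H_1+H_3-2H_{13})-4H_{13}+2H_{123}+H_{134},\\
  \cB H_{23}&=\ep(H_2+H_3-2H_{23})-2H_{23}+H_{123}+H_{234}.
\end{align*}
Apply~\eqref{eq:two} to the patterns $(0,S,\emptyset)$, $(1,S,\emptyset)$,
$(2,\{1\},\emptyset)$ and $(0,\{1\},\{1\})$. It shows that each of the following
four expressions is $O(\ep^4)$:
\begin{align}
  &\cB A_S+\ep(B_{S-1}-A_S)+r\ep(B_S-A_S),\label{eq:E0}\\[3pt]
  &\bigl\{\cB B_S+\ep D_{S-1}-(1+\ep)B_S+A_{S+1}-A_{\{1\}\cup(S+1)}\bigr\}
   \notag\\
  &\qquad+r\bigl\{\ep D_S-(1+\ep)B_S+A_S-A_{S|1}\bigr\},\label{eq:E1}\\[3pt]
  &\bigl\{\cB D_1-(1+\ep)D_1+B_2-B_{12}+\ep^{-1}(A_{13}-A_{123})\bigr\}\notag\\
  &\qquad+r\bigl\{\ep F_1-(1+\ep)D_1+B_1-B_{1|1}
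   +\ep^{-1}(A_{1|1}-A_{1|12})\bigr\},\label{eq:E2}\\[3pt]
  &\bigl\{\ep A_{\emptyset|1}-2(1+\ep)A_{1|1}+A_{12|1}\bigr\}
   +r\bigl\{\ep A_1-2(1+\ep)A_{1|1}+A_{1|12}\bigr\}.\label{eq:E3}
\end{align}

Each line below treats one quantity, already known up to $O(\ep^n)$. We write it
as its known part plus $y\ep^n$ and substitute it in its equation. The terms of
order less than $n$ cancel. We display the coefficient of $\ep^n$, which must be
$O(\ep)$, and this determines $y$ up to $O(\ep)$.

\emph{Single sites, order $n=2$.} In~\eqref{eq:E0} the term containing $r$ is
$O(\ep^3)$. For $k\ge2$, equations~\eqref{eq:E0} and~\eqref{eq:E1} give
\begin{align*}
  A_1:&\quad -\tfrac12-2y+\tfrac12-\tfrac12,
   &y&=-\tfrac14,\\
  A_k:&\quad -\tfrac12-2y+\tfrac12+\tfrac12,
   &y&=\tfrac14,\\
  B_1:&\quad \bigl\{-\tfrac12-2y+\tfrac12-y-\tfrac12+\tfrac14-\tfrac12\bigr\}
   +r\bigl\{\tfrac34-y-\tfrac12-\tfrac14-\tfrac14\bigr\},
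   &y&=-\tfrac14,\\
  B_k:&\quad \bigl\{-\tfrac12-2y+1+\tfrac34-y-\tfrac12+\tfrac14-\tfrac14\bigr\}
   +r\bigl\{\tfrac34-y-\tfrac12+\tfrac14-\tfrac14\bigr\},
   &y&=\tfrac14 .
\end{align*}
These values do not depend on $r$, so they hold on both sides. For
$S=\emptyset$, equation~\eqref{eq:E1} reads
$(1+r)\ep(D_\emptyset-1)=A_1+rA_{\emptyset|1}+O(\ep^4)$. Hence
\begin{equation}\label{eq:D0}
  D_\emptyset=\tfrac32-\tfrac14\ep+O(\ep^2).
\end{equation}

\emph{The case $m=0$, order $n=3$.} The term of~\eqref{eq:E0} containing $r$ is
now known to be $O(\ep^4)$ for $|S|\in\{1,2\}$. Using~\eqref{eq:E3} for
$A_{1|1}$ and~\eqref{eq:E0} for the other lines, we obtain in turn
\begin{align*}
  A_{12}:&\quad -1-2y+\tfrac58-\tfrac12, &y&=-\tfrac7{16},\\
  A_{13}:&\quad -\tfrac12-4y+\tfrac54+\tfrac14-\tfrac14, &y&=\tfrac3{16},\\
  A_{23}:&\quad \tfrac12-1-2y+\tfrac58+\tfrac58, &y&=\tfrac38,\\
  A_{1|1}:&\quad (1+r)\bigl(-\tfrac14-2y-\tfrac12+\tfrac14\bigr),
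   &y&=-\tfrac14,\\
  A_1:&\quad \tfrac14-2y-\tfrac7{16}+\tfrac14, &y&=\tfrac1{32},\\
  A_2:&\quad -\tfrac14-2y-\tfrac7{16}+\tfrac38-\tfrac14-\tfrac14,
   &y&=-\tfrac{13}{32}.
\end{align*}

\emph{The terms depending on $r$.} For $B_{12}$, at order $n=3$,
equation~\eqref{eq:E1} gives
\begin{multline*}
  \bigl\{-1-2y+\tfrac58-y-\tfrac12+\tfrac38-\tfrac58\bigr\}
  +r\bigl\{\tfrac34-y-\tfrac12-\tfrac7{16}-\tfrac14\bigr\}\\
  =-\bigl(3y+\tfrac98\bigr)-r\bigl(y+\tfrac7{16}\bigr),
\end{multline*}
so $y=-\frac7{16}+\kappa$. For $D_1=\frac34\ep+y\ep^2$, at order $n=2$,
equation~\eqref{eq:E2} gives
\begin{multline*}
  \bigl\{-\tfrac14-\tfrac34-2y+\tfrac34-y-\tfrac34+\tfrac14-\tfrac12
  +\tfrac3{16}-\tfrac58\bigr\}\\
  +r\bigl\{\tfrac54-y-\tfrac34-\tfrac14-\tfrac14-\tfrac14-\tfrac14\bigr\}
  =-\bigl(3y+\tfrac{27}{16}\bigr)-r\bigl(y+\tfrac12\bigr),
\end{multline*}
so $y=-\frac12-\kappa$. By~\eqref{eq:D0}, on the other hand,
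$D_\emptyset A_1=\frac34\ep-\frac12\ep^2+O(\ep^3)$. Finally, for $B_1$, at order
$n=3$, equation~\eqref{eq:E1} gives
\begin{multline*}
  \bigl\{\tfrac14-2y-\tfrac7{16}+\kappa-y+\tfrac14-\tfrac{13}{32}
  +\tfrac7{16}\bigr\}
  +r\bigl\{-\tfrac12-\kappa-y+\tfrac14+\tfrac1{32}+\tfrac14\bigr\}\\
  =-(3+r)\bigl(y-\tfrac1{32}\bigr)+(1-r)\kappa,
\end{multline*}
so $y=\frac1{32}+\frac{1-r}{3+r}\kappa$. This proves all the assertions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
By symmetry we may take $i=1$. With $p_j(S):=p_j(S,\emptyset)$,
\[
  c^1_S=\sum_{j\ge1}\bigl(p_j(S)\,p_0(\emptyset)-p_j(\emptyset)\,p_0(S)\bigr).
\]
By Proposition~\ref{prop:leading}, the $j$-th term is $O(\ep^{j+|S|+1})$. By
Lemma~\ref{lem:apriori}, the terms with $j\ge4$ add up to $O(\ep^{4+|S|})$. This
gives the bounds for $|S|\ge2$. For every nonempty $S$, it also gives
\[
  \frac{c^1_S}{\mu(m=0)^2}
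  =\ep(B_S-B_\emptyset A_S)+\ep^2(D_S-D_\emptyset A_S)+O(\ep^5),
\]
where the second term is $O(\ep^{3+|S|})$. Since $\mu(m=0)=1+O(\ep)$, the
remaining assertions follow from Lemma~\ref{lem:expansion} and the identity
$\frac{1-r}{3+r}-1=-\frac{2(1+r)}{3+r}$.
\end{proof}

\section{The strict inequality}\label{sec:strict}

We can now determine the speed.

\begin{proposition}[Sign of the edge speeds]\label{prop:strict}
Uniformly over admissible measures,
\[
  v(\mu)=\frac{\rho}{1+\rho}\bigl(\sigma-\Phi(\rho)\bigr)\ep^5+O(\ep^6).
\]
\end{proposition}

The proof rests on the covariance formula announced in the introduction. Define
the \emph{gain} of type $i$ by
\[
  \gamma_i:=1+\ep\,\psi(G_i),
  \qquad
  \psi(g):=\sum_{k=1}^{g}(1-2^{-k}).
\]
The name has the following explanation, which the proof does not use. Under
births behind the edge alone, a gap of length $g$ is replaced by $0$ at rate $1$
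and by $g-1$ at rate $1$. The expected time integral of $G_i$ is then $\psi(g)$.
An advance moves the edge by one unit and resets $G_i$ to $0$. To first order,
it thus also saves an expected retreat of $\ep\psi(G_i)$.

\begin{lemma}\label{lem:russo}
We have
\[
  \Bigl(1+\frac1r\Bigr)v(\mu)
  =\ep_2-\ep_1+\Cov_\mu(\chi,\gamma_1)-\Cov_\mu(\chi,\gamma_2)+O(\ep^6).
\]
\end{lemma}

\begin{proof}
Let $\Delta_S:=x^1_S-x^2_S$ and $e_S:=c^1_S-c^2_S$. In~\eqref{eq:one}, the term
containing $\chi$ equals
\[
  \mu(\chi)\,(x^i_{S-1}-x^i_S)+c^i_{S-1}-c^i_S ,
\]
and the factor $\mu(\chi)=O(\ep)$ is the same for both sides. Moreover,
\[
  \mu(S\subseteq\theta V^i)
  =\sum_{g=0}^{3}\bigl(x^i_{S^g}-x^i_{S^g\cup\{g+1\}}\bigr)+O(\ep^4),
\]
and $\ep_2-\ep_1=O(\ep^5)$. Subtracting the two equations~\eqref{eq:one}, we get
\begin{equation}\label{eq:Delta}
  \sum_{(k,k')\in\partial S}(\Delta_S-\Delta_{S\cup k'})
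  =e_{S-1}-e_S+O(\ep)\sum_{S'}|\Delta_{S'}|+O(\ep^5),
\end{equation}
where $S'$ ranges over a finite family depending only on $S$.

We claim that $\Delta_S=O(\ep^4)$ for every $S$. This is clear for
$S=\emptyset$, and for $|S|\ge4$ it follows from Lemma~\ref{lem:apriori}.
Suppose that $\Delta_S=O(\ep^n)$ for all $S$, where $0\le n\le3$. By
Proposition~\ref{prop:cov}, the right side of~\eqref{eq:Delta} is
$O(\ep^{n+1})$. Treating $|S|=3,2,1$ in this order gives
$\Delta_S=O(\ep^{n+1})$ for all $S$. The claim follows by induction.

For $S=[1,k]$, equation~\eqref{eq:Delta} now becomes
\[
  2\Delta_{[1,k]}-\Delta_{[1,k+1]}=-e_{[1,k]}+O(\ep^5).
\]
Multiply by $1-2^{-k}$ and sum over $1\le k\le4$. Each $\Delta_{[1,k]}$ with
$k\le4$ receives the coefficient $1$, and $\Delta_{[1,5]}=O(\ep^5)$. By
Lemma~\ref{lem:apriori}, gaps of length at least $5$ contribute $O(\ep^5)$ to
the means and covariances below. Hence
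\begin{align*}
  \mu(G_2)-\mu(G_1)
  &=\sum_{k=1}^{4}(1-2^{-k})\,e_{[1,k]}+O(\ep^5)\\
  &=\Cov_\mu(\chi,\psi(G_1))-\Cov_\mu(\chi,\psi(G_2))+O(\ep^5).
\end{align*}
It remains to insert this in~\eqref{eq:v}, noting that
$(\ep_2-\ep_1)\mu(G_2)=O(\ep^6)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
By Proposition~\ref{prop:cov} and Lemma~\ref{lem:apriori},
\[
  \Cov_\mu(\chi,\gamma_1)
  =\ep\bigl(\tfrac12c^1_{\{1\}}+\tfrac34c^1_{\{1,2\}}\bigr)+O(\ep^6)
  =K(r)\,\ep^5+O(\ep^6),
\]
where
\[
  K(r):=\frac{3}{16(3+r)}\Bigl(\frac34-\frac{1+r}{3+r}\Bigr)
  =\frac{3(5-r)}{64(3+r)^2}.
\]
In the same way, $\Cov_\mu(\chi,\gamma_2)=K(1/r)\ep^5+O(\ep^6)$. The identity
\[
  r(5r-1)(r+3)^2-(5-r)(3r+1)^2=(r^2-1)(5r^2+38r+5)
\]
shows that $K(1/r)-K(r)=\Phi(r)$. We conclude by Lemma~\ref{lem:russo}
and~\eqref{eq:param}.
\end{proof}

\begin{remark}
The asymmetry comes from the time scales. Against a much faster opponent, the
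blocking averages out, and indeed $K(r)\to0$ as $r\to\infty$. Against a much
slower one, the edge faces an almost fixed wall, and $K(r)\to5/192$ as $r\to0$.
The faster type thus tends to be free to advance when an advance is worth more.
\end{remark}

\section{From the interface to exclusion}\label{sec:exclusion}

It remains to pass from a single interface to arbitrary initial configurations.
Since we work in dimension one with nearest neighbors, no renormalization is
needed.

\begin{proposition}[Exclusion]\label{prop:exclusion}
Consider the process of Section~\ref{sec:speeds}. If $L_t\to-\infty$ almost
surely, then type $2$ excludes type $1$. If $R_t\to+\infty$ almost surely, then
type $1$ excludes type $2$.
\end{proposition}

Let $\Xi$ be the process started with type $2$ at every site.

\begin{lemma}\label{lem:coupling}
Let $\xi^-$ start with type $1$ on $(-\infty,a)$ and type $2$ on $[a,\infty)$,
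and let $L^-_t$ be its leftmost site of type $2$. Then $\xi^-_t=\Xi_t$ on
$[L^-_t,\infty)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
This holds at time $0$. While $L^-$ is constant, the site $L^-$ is of type $2$
in both processes. Arrows entering it have no effect, so the processes evolve
identically on $[L^-,\infty)$. A jump of $L^-$ to the right only shrinks this
half-line. A jump to the left is caused by an arrow from $L^-$ which type $2$
can use, and its target is then of type $2$ in both processes. There are
finitely many jumps in finite time, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exclusion}]
By symmetry, it is enough to prove the first assertion. Let $\xi^-$ be as in
Lemma~\ref{lem:coupling}, with $a=-n$. Let $\xi^+$ start with type $2$ on
$(-\infty,n]$ and type $1$ elsewhere, and let $L^+_t$ be its rightmost site of
type $2$. By assumption and by reflection, $L^-_t\to-\infty$ and
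$L^+_t\to+\infty$ almost surely. Since $\sup_tL_t<\infty$ almost surely, the
event
\[
  E_n:=\{L^-_t\le0\text{ and }L^+_t\ge1\text{ for all }t\ge0\}
\]
has probability tending to $1$ as $n\to\infty$.

On $E_n$, Lemma~\ref{lem:coupling} and its reflected version show that $\xi^-$
and $\xi^+$ agree on $\{0,1\}$ at all times. Let $\zeta_t$ equal $\xi^-_t$ on
$(-\infty,1]$ and $\xi^+_t$ on $[0,\infty)$. Every arrow and every mark lies
within one of these two half-lines, so $\zeta$ follows the rules of the
graphical construction. It is therefore the process started with type $2$ on
$[-n,n]$ and type $1$ elsewhere, and it agrees with $\Xi_t$ on $[L^-_t,L^+_t]$.
If $\xi_0$ is any configuration equal to $2$ on $[-n,n]$, monotonicity gives
$\zeta_t\le\xi_t\le\Xi_t$ for the order $1<0<2$. Hence, on $E_n$,
\begin{equation}\label{eq:agree}
  \xi_t=\Xi_t\quad\text{on }[L^-_t,L^+_t],\qquad\text{for all }t\ge0 .
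\end{equation}

Now let $\xi_0$ have infinitely many sites of type $2$, and let $x$ be one of
them. Consider the following event. During $[0,1/2]$, each site of $[x-n,x+n]$
receives one $1$-mark. During $[1/2,1]$, successive $2$-arrows lead from $x$ to
both ends of this interval. No other arrow or mark touches the interval during
$[0,1]$. This event makes $\xi_1=2$ on $[x-n,x+n]$, and its probability is
positive and independent of $x$. For sites $x$ far enough apart, these events
are independent. So, almost surely, $\xi_1$ equals $2$ on some translate of
$[-n,n]$.

Let $\Xi'$ be the process started at time $1$ with type $2$ everywhere. By the
Markov property, translation invariance and~\eqref{eq:agree}, the event
\[
  \{\text{for every }x\in\Z,\ \xi_t(x)=\Xi'_t(x)\text{ for all large }t\}
\]
has probability at least $\PP(E_n)$ for every $n$, and thus has probability one.
Since $\Xi'$ has no site of type $1$ and converges in law to $\bar\nu_2$, both
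conditions in the definition of exclusion hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:speeds} and~\ref{prop:strict}, almost surely all limit
points of $R_t/t$ and of $L_t/t$ lie within $C\ep^6$ of
\[
  \frac{\rho}{1+\rho}\bigl(\sigma-\Phi(\rho)\bigr)\ep^5 .
\]
For $\ep=1/\lambda$ small enough, both edges therefore tend to $-\infty$ if
$\sigma<\Phi(\rho)$, and to $+\infty$ if $\sigma>\Phi(\rho)$.
Proposition~\ref{prop:exclusion} completes the proof.
\end{proof}

\end{document}
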